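\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
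\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\hh}{\hat h}
\newcommand{\ov}{\overline}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\rk}{\mathrm{rk}\,}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\sm}{\mathrm{sm}}

\begin{document}

\title[Uniform Mordell--Lang for torus torsors]
{A uniform Mordell--Lang theorem for torus torsors and 1-motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{11G35, 11G50, 14G05, 14K15}
\keywords{line bundles, 1-motives, Mordell--Lang, integral points, canonical heights}

\begin{abstract}
Let $P$ be a torsor under a torus over an abelian variety, for instance the space of 1-motives with given graded pieces. In general $P$ is not a group. We prove that it nevertheless satisfies the uniform Mordell--Lang theorem over $\Qb$: a set of rank $\rho$ on a subvariety $Y\subset P$ is covered by $c^{1+\rho}$ sub-torsors contained in $Y$, where $c$ depends only on dimensions and degrees. We deduce that the complement of an ample divisor in an abelian variety $A$ over a number field $K$ has at most $c^{|S|+\rk A(K)}$ $S$-integral points. We also bound uniformly the number of terms of an elliptic divisibility sequence which are sums of $k$ $S$-units.
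\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety over $\Qb$ and let $Y\subset A$ be closed. By theorems of Faltings \cite{F1,F2} and Hindry \cite{Hi}, the points of $Y$ in a subgroup of finite rank $\rho$ are covered by finitely many cosets contained in $Y$. Vojta \cite{V1} and McQuillan \cite{McQ} extended this to semi-abelian varieties. It is now known that $c^{1+\rho}$ cosets suffice, with $c$ depending only on dimensions and degrees. See \cite{ESS} for linear subvarieties of tori, \cite{DGH,K1} for curves, Gao--Ge--K\"uhne \cite{GGK} for abelian varieties and Han--Luo--Yu \cite{HLY} for semi-abelian varieties.

Given line bundles $L_1,\dots,L_r$ on $A$, remove their zero sections and form the torsor
\[
\pi: P=L_1^\times\times_A\dots\times_A L_r^\times\longrightarrow A
\]
under $T=\Gm^r$. It is a semi-abelian variety when all the morphisms $\varphi_{L_j}:A\to A^*$ vanish. Otherwise it has no group law, and only the Theorem of the Cube remains. These torsors occur in several ways.
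\begin{itemize}
\item The 1-motives $[\ZZ^p\to G]$, with $G$ an extension of $A$ by $\Gm^q$, are the points of a product of $pq$ Poincar\'e torsors over $A^p\times (A^*)^q$ \cite[10.2]{D}.
\item The complement of an effective divisor $D\subset A$ is a closed subvariety of $\cO(D)^\times$.
\item The fibres of a mixed Shimura variety over its pure quotient, which are among the spaces in Pink's conjecture \cite{P}, are of this type.
\end{itemize}
Bertolin and Brochard \cite{BB} carried $\varphi_L$ and the Theorem of the Cube over to 1-motives. We ask for the arithmetic counterpart of this kind of extension:
\begin{enumerate}
\item Does the Mordell--Lang theorem hold for $P$, in the absence of a group law?
\item If so, does it hold uniformly in $A$, in the $L_j$ and in $Y$?
\end{enumerate}

Both answers are positive. To state them we need substitutes for cosets and for the rank. A \emph{sub-torsor} is an irreducible closed subvariety of $P$ which is a torsor, under a closed subgroup of $T$, over a coset of an abelian subvariety of $A$. The Theorem of the Cube provides each $L_j$ with a canonical norm $\|\cdot\|_v$ at every place $v$. For $x=(x_1,\dots,x_r)\in P(\Qb)$ put
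\[
\lambda(x)=(\lambda_{j,v}(x))_{j,v},\qquad \lambda_{j,v}(x)=-\log\|x_j\|_v .
\]
The \emph{rank} of $\Sigma\subset P(\Qb)$ is the dimension of the real affine span of the vectors $(\pi(x),\lambda(x))$ for $x\in\Sigma$, where $\pi(x)$ is taken in $A(\Qb)\otimes\RR$.

To measure degrees, choose an ample line bundle $\Theta$ on $A$ such that all $\Theta\pm L_j$ are ample. Let $\ov P$ be the fibre product of the bundles $\PP(\cO\oplus L_j)$, which have sections $[0]_j$ and $[\infty]_j$. The class $(r+1)\pi^*\Theta+\sum_j([0]_j+[\infty]_j)$ is ample on $\ov P$. The degree of a closed subset of $P$ is the sum of the degrees of the closures of its components.

\begin{theorem}\label{thm:main}
For all $g,r,\Delta$ there is a constant $c$ with the following property. Let $P$ be a $\Gm^r$-torsor over an abelian variety $A/\Qb$ of dimension $g$, with $\Theta^g\le\Delta$, and let $Y\subset P$ be closed of degree at most $\Delta$. Then every $\Sigma\subset Y(\Qb)$ of finite rank $\rho$ is covered by at most $c^{1+\rho}$ sub-torsors contained in $Y$.
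\end{theorem}

If $P$ is semi-abelian, then sub-torsors are cosets and $(\pi,\lambda)$ is a homomorphism. So the theorem contains the results of \cite{GGK,HLY} over $\Qb$ for polarizations of bounded degree; its proof uses neither of them, and no Ax--Schanuel theorem. For other torsors, the closest results we know in the literature are the finiteness theorems of Faltings \cite{F1} and Vojta \cite{V2} on complements of divisors in abelian and semi-abelian varieties.

\medskip
\textbf{Integral points}: Let $K$ be a number field, $S$ a finite set of places containing the archimedean ones, and $\cO_S$ the ring of $S$-integers. A \emph{connected model} of $A/K$ is a smooth separated group scheme of finite type over $\cO_S$, with connected fibres and generic fibre $A$. The identity component of the N\'eron model is an example, so no assumption on the reduction is made.

\begin{corollary}\label{cor:integral}
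Let $\cP$ be a $\Gm^r$-torsor over a connected model of $A$, with generic fibre $P$, and let $Y\subset P$ be as in Theorem~\ref{thm:main}. Then $Y\cap\cP(\cO_S)$ is covered by at most $c(g,r,\Delta)^{|S|+\rk A(K)}$ sub-torsors contained in $Y_{\Qb}$.
\end{corollary}

For Poincar\'e torsors over an abelian scheme, $\cP(\cO_S)$ is the set of 1-motives over $\cO_S$ with the given graded pieces. In that case the corollary is a uniform Shafarevich theorem for families of 1-motives. The second example above gives a uniform version of the theorems of Siegel and Faltings; for elliptic curves, compare \cite{Si}.

\begin{corollary}\label{cor:siegel}
Let $\cA$ be a connected model of $A$, and let $\mathcal D$ be an effective Cartier divisor on $\cA$ whose generic fibre is ample of degree at most $\Delta$. Then
\[
\#(\cA\setminus\mathcal D)(\cO_S)\le c(g,\Delta)^{|S|+\rk A(K)} .
\]
\end{corollary}

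The next application uses subvarieties of $P$ which are neither of the second kind nor contained in a semi-abelian variety in any evident way. Let $Q$ be a rational point of infinite order on a Weierstrass equation over $\ZZ$, and let $W_n^2$ be the denominator of $x(nQ)$, with $W_n>0$.

\begin{corollary}\label{cor:eds}
Assume that $S$ contains the places of $K$ at which $Q$ has singular reduction. Then $W_n$ is a sum of at most $k$ elements of $\cO_S^\times$ for at most $c(k)^{|S|}$ integers $n\geq1$.
\end{corollary}

Thus only finitely many $W_n$ are Fibonacci or Mersenne numbers, and in any base the number of non-zero digits of $W_n$ tends to infinity.

\medskip
\textbf{The method}: As in \cite{R1,DGH,GGK} we treat large and small points separately. Both cases rest on one line bundle $M_\delta$ on a power of $P$. The ratio of two points $x,y\in L^\times$ lies in $L_{\pi(x)}\otimes L_{\pi(y)}^{-1}$, and $M_\delta$ measures the size of such ratios. It is nef only after adding $\delta^{-1}$ times a difference class from $A$ and $\delta$ times an ample class. The main point is that it is big \emph{uniformly in $\delta$} (Proposition~\ref{prop:big}). This has two consequences.
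\begin{enumerate}
\item A Vojta inequality for torsors, uniform in families (Proposition~\ref{prop:vojta}). The proof follows the pattern of Vojta and Faltings \cite{V1,F1}, see also \cite{R2}. The small section comes from arithmetic bigness, as in the variant due to Yuan which is used in \cite{HLY}.
\item A gap principle (Proposition~\ref{prop:gap}), which includes a uniform Bogomolov statement. Its models are \cite{DGH,K1,GGK}; for semi-abelian varieties see also \cite{Hu}. Perturbations tending to zero were used for semi-abelian varieties in \cite{V1,K2}, and the role of the diagonal goes back to Ullmo and Zhang \cite{U,Z}. We replace their comparison of two measures by a box principle.
\end{enumerate}

\section{Notation}\label{sec:notation}

Varieties are defined over $\Qb\subset\CC$ and tensor products are written additively. We assume $r\ge1$, since a trivial factor can always be added. For a place $v$ of a number field $K$ we put $n_v=[K_v:\QQ_v]/[K:\QQ]$.

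A base point $e\in P$ above $0$ is a rigidification of the $L_j$. The canonical norms are the bounded continuous norms for which this rigidification and the cube isomorphism are isometries. They commute with tensor products, with pullback by homomorphisms, and with translations up to a constant at each place \cite[\S9.5]{BG}. Hence the rank of a set does not depend on $e$. We put $\|\lambda\|=\sum_{j,v}n_v|\lambda_{j,v}|$.

The \emph{theta group} $\cG(P)$ is the group of automorphisms of the torsor $P$ which cover a translation of $A$. It is an extension of $\bigcap_j\ker\varphi_{L_j}$ by $T$ and acts freely on $P$. Its connected subgroups are semi-abelian.

On each quasi-projective variety we fix a height $h\ge1$ coming from an immersion in a projective space. If $B$ is affine and $b\in B(\Qb)$, then $c_v(b)$ stands for a quantity $C(\log^+\|b\|_v+\kappa_v)$, where $\kappa_v\geq 0$ is zero for almost all $v$. Thus $\sum n_vc_v(b)\ll h(b)$. We use two standard facts.
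\begin{enumerate}[(H1)]
\item If $f$ is a morphism, then $h(f(x))\ll h(x)$. If $f$ is quasi-finite, then also $h(x)\ll h(f(x))$.
\item Let $B$ be affine and let $\cX/B$ be projective and flat, with a polarized endomorphism $f$, say $f^*L\simeq4L$. Give $L$ its invariant norms. If sections $\gamma_0,\dots,\gamma_N$ generate $L$, then $|\log\max_l\|\gamma_l\|_v|\le c_v(b)$ on the fibre over $b$. The same holds for sections generating a multiple of $L$ on a closed subscheme of an affine base change. This follows from Tate's telescoping sum and the Nullstellensatz, cf.\ \cite{CS}.
\end{enumerate}

We use the adelic line bundles $\ov L$ of Yuan and Zhang \cite{YZ} on a quasi-projective variety $U$ of dimension $n$ over a number field. The geometric part of $\ov L$ is written $L$. Arithmetic degrees are normalized like heights, and $\ov L(w)$ is the twist at the archimedean places which adds $w$ to all heights.
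\begin{enumerate}[({A}1)]
\item The invariant extension of the polarization of a family of polarized endomorphisms is nef \cite[\S6.1]{YZ}.
\item If $\ov M,\ov J$ are nef, then $\widehat{\vol}(\ov M-\ov J)\ge \ov M^{n+1}-(n+1)\ov M^n\ov J$ (\cite{Y}, \cite[\S5.2]{YZ}). In particular, if $w\ge0$ and
\begin{equation}\label{eq:siu}
w\,(M^n-nM^{n-1}J)>\ov M^n\ov J,
\end{equation}
then a positive multiple of $\ov M(w)-\ov J$ has a non-zero section of norm at most $1$ everywhere.
\item If $\widehat{\vol}(\ov L)>0$, then the essential minimum of $h_{\ov L}$ is at least $\widehat{\vol}(\ov L)/((n+1)\vol(L))$. If $\ov L$ is nef and $L^n>0$, it is at least $\ov L^{n+1}/((n+1)L^n)$ \cite[\S5.3]{YZ}.
\item If $\ov L_1,\dots,\ov L_n$ are nef, then $L_1\cdots L_n=\int_{U(\CC)}c_1(\ov L_1)\cdots c_1(\ov L_n)$ \cite{Guo}.
\end{enumerate}

Finally we recall Faltings's product theorem (\cite[Theorem 3.3]{F1}, \cite{Ev}). The \emph{index} of a non-zero function of $m$ blocks of variables at a point, for the weights $d_1,\dots,d_m$, is the least value of $\sum|I_i|/d_i$ over the multi-indices $I=(I_1,\dots,I_m)$ of its non-zero Taylor coefficients.

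\begin{theorem}\label{thm:product}
Given $n_1,\dots,n_m$ and $\sigma>0$, there is a constant $C$ with the following property. Let $\Phi\neq0$ be a form on $\prod\PP^{n_i}$ of multidegree $(d_i)$, with $d_i\ge Cd_{i+1}$, and of index at least $\sigma$ at an algebraic point $(q_i)$ for the weights $d_i$. Then for some $i$ there is a non-zero form $G$ on $\PP^{n_i}$ with $G(q_i)=0$, $\deg G\le C$ and $d_i\,h(G)\le C(d_1+\dots+d_m+h(\Phi))$.
\end{theorem}

\section{Subvarieties of torus torsors}\label{sec:sub}

\begin{definition}
Let $Y\subset P$ be closed and irreducible, and let $A_Y$ be the smallest coset containing $\pi(Y)$. We say that $Y$ is \emph{generating} if $A_Y=A$. We denote by $\Stab(Y)$ the stabilizer of $Y$ in the theta group of $P|_{A_Y}$, and we say that $Y$ is \emph{rigid} if $\Stab(Y)$ is finite.
\end{definition}

In a family, the coset $A_Y$ and the group $\Stab(Y)$ of the geometric generic fibre spread out over a dense open subset of the base. So do the two properties just defined.

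\begin{lemma}\label{lem:generic}
Let $k\subset k'$ be algebraically closed fields of characteristic $0$, and let $Y\subset P$ be rigid and generating over $k$. Let $Y'\subset Y_{k'}$ be closed and irreducible, and assume that it contains a point $y$ which is generic in $Y$ over $k$. Then $Y'$ is rigid.
\end{lemma}

\begin{proof}
Assume that $G=\Stab(Y')^0$ is non-trivial. If $G$ contains a non-trivial subtorus $T'\subset T$, then $T'y\subset Y$. As $T'$ is defined over $k$, it stabilizes $Y$, which is excluded. So $G$ is an abelian variety, isogenous to its image $C\subset A$, and $C$ is defined over $k$.

The $L_j$ become trivial on the orbit $Gy$. Hence there is $q\ge1$ such that all $qL_j$ are trivial on $\pi(y)+C$. By the Theorem of the Square, the set of $a\in A$ such that all $qL_j$ are trivial on $a+C$ is a fibre of the homomorphism $a\mapsto(q\varphi_{L_j}(a)|_C)_j$. It is defined over $k$ and contains $\pi(y)$, so it contains $\pi(Y)$ and is equal to $A$. By the symmetry of $\varphi_{L_j}$ we get $C\subset\ker\varphi_{L_j}$.

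The preimage of $C$ in $\cG(P)$ is an extension of $C$ by $T$ whose underlying torsor $P|_C$ is torsion. So it contains an abelian subvariety $C'$, defined over $k$, which maps onto $C$. Trivializations of the $qL_j$ define a morphism $P|_{\pi(y)+C}\to T$ whose fibres are finite \'etale over $\pi(y)+C$. The complete varieties $Gy$ and $C'y$ are both equal to the component through $y$ of one fibre. Thus $C'y\subset Y$, and $C'$ stabilizes $Y$. This is a contradiction.
\end{proof}

Over $\CC$, let $V$ be the universal cover of $A$. By the Appell--Humbert theorem, the universal cover of $P$ is $V\times\CC^r$, with coordinates $(z,u)$ in which
\[
\lambda_j=-\mathrm{Re}\,u_j+\tfrac12\fh_j(z,z).
\]
Here $\fh_j$ is the suitably normalized Hermitian form of $L_j$, linear in the first variable. A deck transformation above a period $\ell$ sends $u_j$ to $u_j+\fh_j(z,\ell)+\text{const}$. The $(1,0)$-forms $\vartheta=(dz,\partial\lambda_1,\dots,\partial\lambda_r)$ identify every tangent space of $P$ with $V\oplus\CC^r$, and in the coordinates $(z,u)$ we have
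\begin{equation}\label{eq:frame}
\vartheta^{-1}(\xi_0,\xi_1,\dots,\xi_r)=\bigl(\xi_0,(\fh_j(\xi_0,z)-2\xi_j)_j\bigr).
\end{equation}

\begin{lemma}\label{lem:antihol}
Let $Y$ be rigid, and let $\xi$ be an antiholomorphic map from a connected open subset of $Y^{\sm}(\CC)$ to $V\oplus\CC^r$. If $\xi(y)\in\vartheta(T_yY)$ for all $y$, then $\xi=0$. In particular $\bigcap_y\vartheta(T_yY)=0$.
\end{lemma}

\begin{proof}
Let $\widetilde Y$ be a connected component of the preimage of $Y^{\sm}$ in $V\times\CC^r$, and let $\mathfrak t$ be the space of vector fields with constant coefficients in $(z,u)$ which are tangent to $\widetilde Y$. By \eqref{eq:frame}, the field $X=\vartheta^{-1}\xi$ has antiholomorphic coefficients. If $f$ is a local equation of $\widetilde Y$, then $df_y(X(y'))$ is holomorphic in $y$, antiholomorphic in $y'$, and zero for $y=y'$. So it vanishes identically, and every value $X(y')$ lies in $\mathfrak t$. It remains to show that $\mathfrak t=0$.

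Let $(\xi_0,\xi')\in\mathfrak t$. Then $\xi_0$ lies in the tangent space $V_Y$ of $A_Y$. If all $\fh_j(\xi_0,\cdot)$ vanish on $V_Y$, the field descends to a $T$-invariant holomorphic field on $P|_{A_Y}$. Its flow lies in $\Stab(Y)$, so the field is zero. In particular $\mathfrak t\cap(0\oplus\CC^r)=0$.

In general, $\mathfrak t$ is stable under the monodromy of $\pi_1(Y^{\sm})$. So it contains $(0,(\fh_j(\xi_0,\ell))_j)$ for each period $\ell$ coming from $\pi_1(Y^{\sm})$, and these vectors must be zero. Such periods span $V_Y$ over $\CC$, because a holomorphic $1$-form without periods on a smooth projective model of $Y$ is zero. We are therefore in the case already treated.
\end{proof}

\noindent\textbf{Centred families.}
Let $\fB$ be the fine moduli scheme of the following data:
\begin{itemize}
\item an abelian variety $A$ of dimension $g$, with a basis of $A[3]$ and a symmetric rigidified ample line bundle $\Theta$;
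\item symmetric rigidified line bundles $L_j^+$ and points $\alpha_j\in A^*$, which define $L_j=L_j^++\alpha_j$ and the pointed torsor $(P,e)$;
\item a closed subscheme $\ov Y\subset\ov P$. We put $Y=\ov Y\cap P$.
\end{itemize}
It is built from Picard and Hilbert schemes over the moduli scheme of polarized abelian varieties \cite{MFK}, and its components are quasi-projective.

Let $b\in\fB$ and let $x\in P_b$ lie above $a$. The translate of $L_j$ by $a$ is $L_j^++\alpha_j+\varphi_{L_j^+}(a)$, and $x$ rigidifies it. So, by moving the base point to $x$, we get a point $\mu(x)\in\fB$ and an isomorphism
\[
\tau_x:(P_b,Y_b,x)\longrightarrow(P_{\mu(x)},Y_{\mu(x)},e).
\]
Both $\mu$ and $(x,y)\mapsto\tau_x(y)$ are morphisms. We have $\mu(\tau_xy)=\mu(y)$ and $\tau_{\tau_xy}\circ\tau_x=\tau_y$.

\begin{definition}
A \emph{centred family} is the universal family $\cY\subset\cP\to\cA$ over a smooth irreducible affine subvariety $B\subset\fB$ such that:
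\begin{itemize}
\item each $\ov Y_b$ is integral of dimension $d\geq1$;
\item each $Y_b$ contains $e$ and is rigid and generating;
\item $\mu(\cY)$ lies in the closure of $B$.
\end{itemize}
\end{definition}

From now until the end of Section~\ref{sec:gap} we fix a centred family and put $m=\dim\cY+1$.

Let $\cA'=\cA\times_B(\cA^*)^r$. Let $L_j'$ be the sum of $L_j^+$ and of the Poincar\'e bundle on the factors of index $0$ and $j$. These bundles are symmetric, and their torsor $\cP'$ restricts to $\cP$ over $\cA\times\{\alpha\}$. Choose a symmetric rigidified line bundle $\Theta'$ on $\cA'$, which is an external sum of a multiple of $\Theta$ and of a bundle on $(\cA^*)^r$. We take it so ample that all $\Theta'\pm4rmL_j'$ are ample and that $\Theta'$ and the $\Theta'+L'_j$ are globally generated. Let $\hh$ be its N\'eron--Tate height, and write $\hh(a)=\hh(a,0)$ for $a\in A_b$. For $x,y\in P_b(\Qb)$ put
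\[
|x:y|=\hh(\pi(x)-\pi(y))+\|\lambda(x)-\lambda(y)\|,\qquad |x|=|x:e| .
\]
The square root of $|x:y|$ is a pseudo-distance, and it is preserved by the maps $\tau$. By (H1) and (H2),
\begin{equation}\label{eq:compare}
\hh(0,\alpha)\ll h(b),\qquad h(x)\asymp h(b)+|x| .
\end{equation}

\begin{lemma}\label{lem:mumford}
The map $\mu$ has finite fibres on each $Y_b$; in particular $\dim B\ge1$. If $y\in Y_b(\Qb)$ and $\mu(y)\in B$, then $|y|\ll h(b)+h(\mu(y))$.
\end{lemma}

\begin{proof}
A polarized abelian variety with a basis of $A[3]$ has no non-trivial automorphism. So if $\mu(y)=\mu(y')$, then $\tau_{y'}^{-1}\tau_y$ is an element of $\Stab(Y_b)$ sending $y$ to $y'$. Now apply (H1) to the quasi-finite map $y\mapsto(b,\mu(y))$.
\end{proof}

Locally on $B(\CC)$, let $\Omega$ be a period matrix of $\cA$. Write $z=p+\Omega q$ with $p,q$ real, and put $\omega=dz-d\Omega\cdot q$. Then $\bar\partial\omega$ is a combination of forms $d\Omega_{kl}\wedge\bar\omega_n$ whose coefficients depend only on $b$. The curvature of the canonical norm of a symmetric rigidified line bundle on the total space is its Hermitian form evaluated on $\omega$ (the Betti form, \cite[\S2]{DGH}, \cite[Ch.~6]{YZ}).

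For $\xi\in T_bB$, let $X_\xi$ be the unique lift of $\xi$ along $P_b$ on which $\omega$ and all the $\partial\lambda_j$ vanish.

\begin{lemma}\label{lem:horizontal}
If $X_\xi$ is tangent to $\cY$ at every point of $Y_b^{\sm}$, then $\xi=0$.
\end{lemma}

\begin{proof}
Write $X=X_\xi$ and extend $\vartheta$ to $\cP$ as $(\omega,\partial\lambda_j)$. Let $\eta$ be a $(1,0)$-vector tangent to $P_b$. Since $\vartheta(X)=0$, the vector $\bar\partial_{\bar\eta}X$, which is tangent to $P_b$, satisfies
\[
\vartheta(\bar\partial_{\bar\eta}X)=-(\bar\partial\vartheta)(\bar\eta,X).
\]
Up to a constant factor, $\bar\partial\partial\lambda_j$ is the curvature of $L_j'$, so it is a Hermitian expression in the form $\omega'$ attached to $\cA'$. We have $\omega'(\eta)=(\omega(\eta),0)$, while $\omega'(X)$ is constant along $P_b$. Together with the description of $\bar\partial\omega$, this gives
\[
\vartheta(\bar\partial_{\bar\eta}X)=\Psi(\omega(\eta))
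\]
for an antilinear map $\Psi:V\to V\oplus\CC^r$ which does not depend on the point of $P_b$.

Let $\eta$ be a local holomorphic vector field on $Y_b^{\sm}$. Since $X$ is a section of the holomorphic bundle $T\cY$ there, $\bar\partial_{\bar\eta}X$ is tangent to $Y_b$. By Lemma~\ref{lem:antihol}, $\Psi(\omega(\eta))=0$. As $Y_b$ is generating, $\Psi=0$, and $X$ is holomorphic on $P_b$.

The field $X$ is $T$-invariant and tangent to the section $e$. It therefore trivializes the first order deformation of the pointed torsor $(P_b\to A_b,e)$ along $\xi$. The symmetric bundles $\Theta$ and $L_j^+$ and the level structure deform uniquely, so the $\alpha_j$ are constant to first order too. The deformation of $\ov Y_b$ is then a section of its normal sheaf which vanishes generically, hence everywhere. Thus $\xi$ is zero in the tangent space of $\fB$.
\end{proof}

\section{Line bundles on powers of a torsor}\label{sec:bundles}

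Let $Q$ be a symmetric rigidified line bundle on an abelian scheme. For $s\geq1$, the isomorphism $[s]^*Q\simeq s^2Q$ lifts $[s]$ to a map $x\mapsto x^{s^2}$ on $Q^\times$ and on $\PP(\cO\oplus Q)$. The function $|\lambda_Q|$, where $\lambda_Q=-\log\|\cdot\|$, is the Green function of $[0]+[\infty]$ which is invariant under $[2]$. If $\Xi$ is symmetric and $\Xi\pm Q$ are ample, then $[0]+[\infty]+\Xi$ polarizes $[2]$. So by (A1)
\begin{equation}\label{eq:nef}
|\lambda_Q|+\ov\Xi\quad\text{is a nef adelic line bundle on }Q^\times .
\end{equation}

Let $(x_1,\dots,x_m)$ denote a point of the fibre power $\cP'^m$ over $B$, lying above $(a_1,\dots,a_m)\in\cA'^m$. Put $\lambda_{ij}=\lambda_j(x_i)-\lambda_j(x_1)$. This is the function $\lambda_Q$ of the symmetric bundle $Q_{ij}=L_j'(a_i)-L_j'(a_1)$, evaluated at the ratio of the $j$-th coordinates of $x_i$ and $x_1$. We define $\ov H_0=\ov\Theta{}'+\sum_j|\lambda_j|$ on $\cP'$, and on $\cP'^m$
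\begin{gather*}
\ov H=\sum_i\ov H_0(x_i),\qquad \ov N=\sum_i\ov\Theta{}'(a_i),\qquad \ov E=\sum_{i\ge2}\ov\Theta{}'(a_i-a_1),\\
\ov M_\delta=\sum_{i\ge2}\sum_j|\lambda_{ij}|+\delta^{-1}\ov E+\delta\ov N\qquad(\delta\in\QQ,\ 0<\delta\le1).
\end{gather*}
The bundles $\ov N$ and $\ov E$ are nef, and so is $\ov H_0$ by \eqref{eq:nef}.

Put $\kappa=1/(4rm)$, and measure tangent vectors with the Hermitian form of $\Theta'$. The value of the Hermitian form of $Q_{ij}$ at $(z_1,\dots,z_m)$ is at most
\[
\kappa\,\|z_i-z_1\|\,\|z_i+z_1\|\le\kappa\bigl(\delta^{-1}\|z_i-z_1\|^2+\delta\|z_i\|^2+\delta\|z_1\|^2\bigr)
\]
in absolute value. Hence $\Xi\pm Q_{ij}$ is ample for $\Xi=2\kappa(\delta^{-1}E+\delta N)$, and
\begin{equation}\label{eq:decomp}
\ov M_\delta=\sum_{i,j}\bigl(|\lambda_{ij}|+\ov\Xi\bigr)+\kappa'(\delta^{-1}\ov E+\delta\ov N)\qquad\text{with }\kappa'\ge\tfrac12 .
\end{equation}
In particular $\ov M_\delta$ is nef.

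\begin{proposition}\label{prop:big}
Let $U$ be a smooth irreducible quasi-projective variety of dimension $n$ with a morphism to $\cP'^m$. Let $\beta$ be the maximal rank of $c_1(\ov E)$ on $U(\CC)$. Assume that at some point of $U(\CC)$ no non-zero tangent vector lies in the kernels of $c_1(\ov E)$ and of all the $\partial\lambda_{ij}$. Then for every nef $\ov J$ on $U$ we have, uniformly in $\delta$,
\[
M_\delta^n\gg\delta^{-\beta},\qquad (M_\delta+J)^n\ll\delta^{-\beta}.
\]
In particular there is a rational $\varepsilon>0$ such that $M_\delta^n-n\varepsilon M_\delta^{n-1}J\ge\varepsilon$ for all $\delta$.
\end{proposition}

\begin{proof}
The difference $M_1+\delta^{-1}E-M_\delta$ is nef, so $(M_\delta+J)^n\le(M_1+J+\delta^{-1}E)^n$. By (A4), the terms containing more than $\beta$ factors $E$ vanish. This gives the upper bound.

The hypothesis on tangent vectors is an open condition, and the real analytic form $c_1(\ov E)$ has rank $\beta$ on a dense open set. Choose a point $u$ where both conditions hold. Let $\phi$ be the convolution of $|\cdot|$ with a smooth compactly supported probability density which is positive at all the $\lambda_{ij}(u)$. Then $|\phi'|\le1$, $\phi''\geq0$ and $\phi''(\lambda_{ij}(u))>0$.

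Multiplication by $q\in\QQ^\times$ on $Q_{ij}^\times$ replaces $|\lambda_{ij}|$ by $|\lambda_{ij}-\log|q|_v|$. It preserves both \eqref{eq:nef} and the geometric part. Moreover $\phi$ is a uniform limit of rational convex combinations of the functions $|\cdot-\log|q||$. By (A4) and the weak continuity of Monge--Amp\`ere measures, $M_\delta^n\ge\int_{U(\CC)}\psi^n$, where $\psi$ is the curvature form obtained by replacing each $|\lambda_{ij}|$ with $\phi(\lambda_{ij})$. Since $|\phi'|\le1$ and $c_1(\ov\Xi)\pm c_1(\ov Q_{ij})\geq0$, formula \eqref{eq:decomp} gives
\[
\psi\ \ge\ \tfrac12\delta^{-1}c_1(\ov E)+\sum_{i,j}\phi''(\lambda_{ij})\,d\lambda_{ij}\wedge d^c\lambda_{ij}.
\]
Near $u$, the $n$-th power of the right-hand side is at least $\delta^{-\beta}$ times a fixed positive volume form. This gives the lower bound. The last assertion follows because $nM_\delta^{n-1}J\le(M_\delta+J)^n$.
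\end{proof}

For positive integers $s_1,\dots,s_m$, let $[s]$ be the map $(x_i)\mapsto([s_i]x_i)$ of $\cP'^m$. The fans used below are a relative form of Tevelev's tropical compactifications \cite{Te}.

\begin{lemma}\label{lem:homog}
Let $Y_1,\dots,Y_m\subset P_b'$ be irreducible, of dimensions $n_i$. Put $Z=\prod Y_i$ and $n=\sum n_i$. Then, for $0\leq k\leq n$,
\[
([s]^*M_\delta)^k([s]^*H)^{n-k}\cdot Z=\prod_is_i^{2n_i}\ \bigl(M_\delta^kH^{n-k}\cdot Z\bigr).
\]
\end{lemma}

\begin{proof}
For a smooth projective fan $\fF$ in $\RR^r$, let $P'_\fF\to A'_b$ be the associated toric bundle, with strata $O(\sigma)$. Call $Y\subset P'_b$ \emph{adapted} if its closure $\ov Y$ satisfies $\dim(\ov Y\cap O(\sigma))\le\dim Y-\dim\sigma$ for every $\sigma\in\fF$.

We first find a fan to which a given $Y$ is adapted. Compactify a smooth dense open subset of $Y$ by a simple normal crossings divisor, so that $\pi$ extends. Consider a stratum of this compactification lying on exactly $l$ boundary components. The orders of the $r$ coordinates along these components define a linear map $\ell:\ZZ^l\to\ZZ^r$. Take $\fF$ such that each cone $\ell(\RR_{\ge0}^l)$ is a union of cones of $\fF$. A point of $\ov Y\cap O(\sigma)$ is the limit of an arc centred on some such stratum, and then $\sigma\subset\ell(\RR_{\geq0}^l)$. The limit is determined by the centre of the arc and by the image in $T/T_\sigma$, under $\ell$, of the leading coefficients of the $l$ boundary equations. Here $T_\sigma$ is the subtorus spanned by $\sigma$. This leaves at most $(\dim Y-l)+(l-\dim\sigma)$ parameters, as required.

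Fix $\fF$ to which all the $Y_i$ are adapted. The map $[s_i]$ extends to a finite endomorphism of $P'_\fF$ preserving the strata, so $[s_i]Y_i$ is adapted too. By the Leray--Hirsch theorem, $H^*(P'_\fF,\QQ)$ is generated by $H^1(A'_b,\QQ)$ and the boundary divisors. On these $[s_i]^*$ acts by $s_i$ and $s_i^2$ respectively. Hence $[s_i]_*[\ov Y_i]=s_i^{2n_i}[\ov Y_i]$ in homology.

Let $f:\cX\to(P'_\fF)^m$ be a smooth projective toric modification on which $M_\delta$ and $H$ are $\QQ$-line bundles. A stratum of $\cX$ of codimension $l'$ maps onto a stratum of some codimension $l$, with fibres of dimension $l-l'$. So if the $Y_i$ are adapted, $f^{-1}(\prod\ov Y_i)$ meets the boundary in dimension less than $n$. Therefore the closure of $Z$ in $\cX$ has class $f^*\prod[\ov Y_i]$. The same holds for $[s]Z$, and the lemma follows from the projection formula.
\end{proof}

\section{Vojta's inequality for torsors}\label{sec:vojta}

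\begin{proposition}\label{prop:vojta}
There are a constant $c$ and a proper closed subset $\cZ\subset\cY$ with the following property. For no $b\in B(\Qb)$ do there exist algebraic points $y_1,\dots,y_m\in Y_b\setminus\cZ$ such that, for all $i$,
\begin{gather*}
|y_1|\ge c\,h(b),\qquad|y_{i+1}|\ge c\,|y_i|,\\
\hh\Bigl(\frac{\pi(y_i)}{\sqrt{|y_i|}}-\frac{\pi(y_1)}{\sqrt{|y_1|}}\Bigr)+\Bigl\|\frac{\lambda(y_i)}{|y_i|}-\frac{\lambda(y_1)}{|y_1|}\Bigr\|\le\frac1c .
\end{gather*}
\end{proposition}

\begin{proof}
Assume the contrary. There are only countably many closed subsets of $\cY$. So we get a sequence of tuples $(b,y_1,\dots,y_m)$, indexed by $\nu\to\infty$, which satisfy the inequalities with $c=\nu$ and such that each sequence $y_i$ is generic in $\cY$. We omit the index $\nu$ and pass freely to subsequences. Implied constants do not depend on $\nu$. Put
\[
R=\nu|y_m|,\qquad s_i=\lfloor\sqrt{R/|y_i|}\rfloor .
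\]
Then $s_i^2|y_i|\sim R$, $s_i/s_{i+1}\to\infty$ and $s_1^2h(b)=o(R)$.

\smallskip
\emph{Step 1: minimal subvarieties.} Fix $i$. Consider a variety $B_i\to B$, a closed subset $\cY_i\subset\cY\times_BB_i$ with fibres of dimension at most $n_i$, and, along a subsequence, points $b_i\in B_i(\Qb)$ above $b$ such that
\[
y_i\in Y_i:=(\cY_i)_{b_i},\qquad h(b_i)=o(|y_i|).
\]
Such data exist, for instance $B_i=B$. We choose them, for $i=1,\dots,m$ in turn, with $n_i$ minimal. By (H1) and \eqref{eq:compare} we have $n_i\ge1$. Note that $s_i^2h(b_i)=o(R)$.

Passing to Zariski closures and to finite covers, we may assume that $(b_i,y_i)$ is a generic sequence in $\cY_i$ and that the fibres are irreducible of dimension $n_i$. We may then shrink $B_i$ at will, and we take it affine. Since $\cY_i$ dominates $\cY$, Lemma~\ref{lem:generic} shows that the geometric generic fibre of $\cY_i$ is rigid. So we may assume that the $Y_i$ are rigid.

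By Noether normalization there are an integer $q$ and $n_i+1$ sections of $qH_0$ which define a finite morphism $p_i:\ov\cY_i\to B_i\times\PP^{n_i}$. Here closures are taken in the projective bundle $\ov\cP$. Let $t_i$ denote the resulting $n_i$ affine coordinates. By (H2), the points of $\ov Y_i$ whose coordinates $t_i$ are roots of unity have height $\ll h(b_i)$. They are dense, so (A3) gives
\begin{equation}\label{eq:htYi}
\ov H{}_0^{\,n_i+1}\cdot\ov Y_i\ll h(b_i).
\end{equation}

\smallskip
\emph{Step 2: the choice of $\varepsilon$ and $\delta$.} Put $Z=\prod Y_i$, $n=\sum n_i$ and $y=(y_i)$. By Lemma~\ref{lem:antihol} and since $m>d$, we can choose successively smooth complex points $y'_i\in Y_i$ with $\bigcap_i\vartheta(T_{y_i'}Y_i)=0$. A tangent vector $(\eta_i)$ at $(y_i')$ in the kernels of $c_1(\ov E)$ and of the $\partial\lambda_{ij}$ satisfies $\vartheta(\eta_i)=\vartheta(\eta_1)$ for all $i$, so it is zero. Thus Proposition~\ref{prop:big} applies to $Z^{\sm}$ with $\ov J=\ov H$.

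The varieties $Z$ belong to one algebraic family. By generic flatness and noetherian induction, the Laurent polynomials $\delta\mapsto M_\delta^kH^{n-k}\cdot Z$ are finite in number, so we may assume that they do not depend on $\nu$. Hence the $\varepsilon$ of Proposition~\ref{prop:big} depends neither on $\delta$ nor on $\nu$. We take $\varepsilon\le1$ and fix $\delta=\varepsilon/2$.

Put $\ov M_s=[s]^*\ov M_\delta$ and $\ov H_s=[s]^*\ov H=\sum s_i^2\ov H_0(x_i)$. We regard them on the closure $\widetilde Z$ of $Z$ in a product of projective bundles on which they are defined. By Lemma~\ref{lem:homog},
\begin{equation}\label{eq:vol}
M_s^n-n\varepsilon M_s^{n-1}H_s\ge\varepsilon\prod s_i^{2n_i}.
\end{equation}
By our assumptions and \eqref{eq:compare}, the heights of $[s]y$ for $\ov E$ and for $\sum|\lambda_{ij}|$ are $o(R)$. Its height for $\ov N$ is at most $mR+o(R)$, and its height for $\ov H$ is $mR+o(R)$. Therefore
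\begin{equation}\label{eq:neg}
h_{\ov M_s-\varepsilon\ov H_s}(y)\le-\tfrac12\varepsilon mR+o(R).
\end{equation}

\smallskip
\emph{Step 3: a small section.} Put $\ov E{}^+=\sum_{i\ge2}\ov\Theta{}'(s_ia_i+s_1a_1)$. By the parallelogram law there are constants $C_i$ such that
\begin{equation}\label{eq:par}
\ov M_s+\delta^{-1}\ov E{}^+=\sum_{i,j}|s_i^2\lambda_j(x_i)-s_1^2\lambda_j(x_1)|+\sum_iC_is_i^2\,\ov\Theta{}'(a_i).
\end{equation}
Choose $C\ge\max(m,C_i)$ with $C-\varepsilon\in q\ZZ$. Then $C\ov H_s-\ov M_s$ is the sum of $\delta^{-1}\ov E{}^+$, of non-negative multiples of the $\ov\Theta{}'(a_i)$, and of an effective adelic divisor supported on the boundary. Using \eqref{eq:htYi} we obtain
\[
\ov M{}_s^n\,\ov H_s\le C^n\,\ov H{}_s^{n+1}\ll\prod s_i^{2n_i}\sum_is_i^2h(b_i)=o(R)\prod s_i^{2n_i}.
\]
By \eqref{eq:siu} and \eqref{eq:vol} there are $k\ge1$ and a non-zero section $F$ of $k(M_s-\varepsilon H_s)$ on $\widetilde Z$, defined over a number field, such that
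\begin{equation}\label{eq:small}
\sum_vn_v\log\sup\|F\|_v\le k\cdot o(R).
\end{equation}
The integer $k$ depends on $\nu$. We take it sufficiently divisible.

\smallskip
\emph{Step 4: the index is large.} Fix finitely many sections $\gamma_l$ generating $\Theta'$ and $\gamma'_{jl}$ generating $\Theta'+L_j'$ over $\cA'$. Let $\cV_i\subset\cY_i$ be a dense affine open subset on which $t_i$ is \'etale over $B_i$ and on which each of these sections is either zero or nowhere zero. By genericity we may assume that $(b_i,y_i)\in\cV_i$. Let $\gamma$ be one of the $\gamma_l$ which is non-zero on $\cV_i$, and let $x_j$ be the tautological section of $L_j$. By (H2), up to errors bounded by $c_v(b)$,
\begin{equation}\label{eq:local}
-\log\|\gamma\|_v=\log\max_l\Bigl|\frac{\gamma_l}{\gamma}\Bigr|_v,\qquad
\lambda_{j,v}-\log\|\gamma\|_v=\log\max_l\Bigl|\frac{\gamma'_{jl}}{x_j\gamma}\Bigr|_v .
\end{equation}

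After shrinking, $\cV_i$ is standard \'etale over $B_i\times\mathbb A^{n_i}$. The implicit function theorem over $\CC_v$, that is the local Eisenstein theorem \cite[\S11.4]{BG}, gives radii $\varrho_{i,v}\le1$, almost all equal to $1$, with
\[
\sum_vn_v\log(1/\varrho_{i,v})\ll h(b_i,y_i)\ll|y_i|
\]
and with the following two properties. The coordinates $t_i$ parametrize a neighbourhood of $y_i$ in $Y_i(\CC_v)$ by the open polydisc of radius $\varrho_{i,v}$. On this polydisc, each non-zero ratio in \eqref{eq:local} has constant absolute value if $v$ is finite, and varies by a factor at most $2$ otherwise. Consequently $\log\|\gamma\|_v$ and the $\lambda_{j,v}$ vary there by at most $c_v(b)$.

Let $\iota$ be the index of $F$ at $y$, in the coordinates $t_i$ and for the weights $s_i^2$. Let $F_I$ be a non-zero Taylor coefficient of weight $\iota$. It is a well-defined element of the fibre of $k(M_s-\varepsilon H_s)$ at $y$.

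For each $v$ and each $i\geq2$, choose the $\gamma_l$ of largest norm at the point $s_ia_i+s_1a_1$ attached to $y$. Let $G_v$ be the product of the $(k/\delta)$-th powers of these sections. It is a section of $k\delta^{-1}E^+$, and by (H2)
\[
\log\sup\|G_v\|_v-\log\|G_v(y)\|_v\le k\,c_v(b).
\]
By \eqref{eq:par}, dividing $FG_v$ by suitable powers of the sections $\gamma(a_i)$ gives an analytic function on the product of the polydiscs. The logarithm of the ratio between $\|FG_v\|_v$ and the absolute value of this function varies by at most $ks_1^2c_v(b)$. The $I$-th Taylor coefficient of $FG_v$ is $F_I\,G_v(y)$. So Cauchy's inequality gives
\[
\log\|F_I\|_v\le\log\sup\|F\|_v+\sum_i|I_i|\log(1/\varrho_{i,v})+ks_1^2c_v(b).
\]
Now sum over $v$. The left-hand side becomes $-k\,h_{\ov M_s-\varepsilon\ov H_s}(y)$. We have $\sum|I_i||y_i|\ll R\iota$, so \eqref{eq:neg} and \eqref{eq:small} give
\[
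\tfrac12\varepsilon m\,kR\le k\cdot o(R)+O(R\iota).
\]
Hence $\iota\gg k$.

\smallskip
\emph{Step 5: conclusion.} Multiply $F$ by one of the $G_v$, by powers of the $\gamma(a_i)$, and by the canonical section of $k$ times the effective divisor of Step~3. We get a non-zero section $F'$ of $k(C-\varepsilon)H_s$. It still satisfies \eqref{eq:small}, by (H2), and its index at $y$ is at least $\iota$.

The bundle $k(C-\varepsilon)H_s$ is a pullback under the generically finite morphism $p=(p_i):\widetilde Z\to\prod\PP^{n_i}$, whose degree is bounded. The norm of $F'$ under $p$ is a non-zero form $\Phi$ of multidegree $(k'ks_i^2)_i$, where $k'=(C-\varepsilon)\deg(p)/q$. Near the smooth point $y$, the quotient $p^*\Phi/F'$ is integral over the local ring, hence regular. As $p$ is \'etale at $y$, the index of $\Phi$ at $p(y)$ for its own multidegree is at least $\iota/(k'k)\gg1$.

The coefficients of $\Phi$ are bounded, at each place, by its supremum on the points whose coordinates all have absolute value $1$. So (H2), applied to the sections defining the $p_i$, gives
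\[
h(\Phi)\ll k\cdot o(R)+k\sum_is_i^2h(b_i)=k\cdot o(R).
\]
By Theorem~\ref{thm:product} there are an index $i$ and a non-zero form $G$ on $\PP^{n_i}$, of bounded degree, with $G(p_i(y_i))=0$ and $h(G)=o(R/s_i^2)=o(|y_i|)$. Along a subsequence, $i$ and $\deg G$ are constant. The subsets $Y_i\cap\{G\circ p_i=0\}$ contain $y_i$ and have dimension less than $n_i$. They are fibres of one family, at parameters $(b_i,G)$ of height $o(|y_i|)$. This contradicts the minimality of $n_i$.
\end{proof}

\section{The gap principle}\label{sec:gap}

Fix a closed embedding $\ov\cP\subset B\times\PP^N$. A \emph{hypersurface section} of $Y_b$ is its intersection with a hypersurface not containing it.

\begin{proposition}\label{prop:gap}
There are a constant $c$ and a dense open subset $B^0\subset B$ such that, for every $b\in B^0(\Qb)$, the set $\{y\in Y_b(\Qb):|y|\le h(b)/c\}$ lies in a hypersurface section of degree at most $c$.
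\end{proposition}

\begin{proof}
Let $U$ be the $(m-1)$-th fibre power of the smooth locus of $\cY\to B$, and let $n=\dim U$. We map $U$ to $\cP'^m$ by $u=(y_2,\dots,y_m)\mapsto(e,y_2,\dots,y_m)$. By \eqref{eq:compare},
\begin{equation}\label{eq:hM}
h_{\ov M_\delta}(u)\le2\delta^{-1}\sum|y_i|+O(\delta\,h(b)).
\end{equation}
A tangent vector of $U$ above $\xi\in T_bB$ which lies in the kernels of $c_1(\ov E)$ and of the $\partial\lambda_{ij}$ is equal to $(X_\xi(y_i))_i$. By Lemma~\ref{lem:horizontal} and since $m-1\ge\dim B$, we can choose the $y_i$ successively so that this forces $\xi=0$. Thus Proposition~\ref{prop:big} applies to $U$. If $d'=\dim\pi(Y_b)$ for general $b$, then $\beta\ge(m-1)d'$. So Lemma~\ref{lem:mumford} gives
\begin{equation}\label{eq:exponent}
n+\beta\ge(m-1)(d+d')+1 .
\end{equation}

Assume that the proposition is false. Then there is a generic sequence $b_\nu$ in $B$ such that the points of $Y_{b_\nu}$ with $|y|\le h(b_\nu)/\nu$ lie in no hypersurface section of degree $\nu$. Let $\chi$ be the Hilbert polynomial of the fibres. For large $\nu$, choose among these points a set $\Sigma_\nu$ of $\chi(\nu)$ points imposing independent conditions on the forms of degree $\nu$. A hypersurface section of fixed degree $l$ contains at most $\chi(\nu)-\chi(\nu-l)=o(\chi(\nu))$ of them. By induction on $k$ we obtain:
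\begin{itemize}
\item[($*$)] a uniformly random element of $\Sigma_\nu^k$ avoids any given proper closed subset of the $k$-th fibre power of $\cY$ with probability tending to $1$.
\end{itemize}

\smallskip
\emph{Step 1: the heights $h(b_\nu)$ are bounded.} Let $\ov J$ be a nef bundle on $B$ whose height is $h+O(1)$, and let $\varepsilon$ be given by Proposition~\ref{prop:big}. For each $\delta$, \eqref{eq:siu} provides a $w$ such that $h_{\ov M_\delta}(u)\ge\varepsilon h(b)-w$ on a dense open subset of $U$. Since $\varepsilon$ does not depend on $\delta$, we can fix $\delta$ so that the last term of \eqref{eq:hM} is at most $\varepsilon h(b)/2$. Then
\[
\sum|y_i|\ge\tfrac14\delta\varepsilon\,h(b)-\tfrac12\delta w
\]
on a dense open subset of $U$. By ($*$) this applies to some tuple in $\Sigma_\nu^{m-1}$, so $h(b_\nu)$ is bounded.

\smallskip
\emph{Step 2: an equidistribution inequality.} Let $K_0\subset\Qb$ be a non-real number field over which the family is defined. Choose $x_0,x_1,\dots,x_m\in\Sigma_\nu$ and $\sigma\in\mathrm{Gal}(\Qb/K_0)$ uniformly and independently, and put
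\[
u=(\tau_{x_1}x_2,\dots,\tau_{x_1}x_m).
\]
This formula defines a rational map from the $m$-th fibre power of $\cY$ to $U$. It is dominant, since it is the identity for $x_1=e$. So by ($*$), the point $u$ lies in any given dense open subset of $U$ with probability tending to $1$. By Step~1 and (H1), $h(u)$ is bounded and $|x_1:x_i|\to0$. Hence $h_{\ov M_\delta}(u)\le O(\delta)+o(1)$ for each fixed $\delta$, by \eqref{eq:hM}.

Let $f\ge0$ be a smooth function with compact support on $U(\CC)$. We claim that the expectation $\mathbf E$ satisfies
\begin{equation}\label{eq:equi}
\limsup_\nu\mathbf E\,f(\sigma u)\le\limsup_{\delta\to0}I_\delta,\qquad I_\delta=\frac1{M_\delta^n}\int f\,c_1(\ov M_\delta)^n .
\end{equation}
Let $\ov\cO(f)$ be the trivial bundle, metrized at the given complex place so that its height is the Galois average of $f$. Write $\ov\cO(f)=\ov J_1-\ov J_2$, where $\ov J_1,\ov J_2$ are nef and come from a projective model of $U$. Put $\ov M=\ov M_\delta(1)$. The points $u$ show that the essential minimum of $\ov M+\ov J_1+\ov J_2$ is bounded independently of $\delta$. By (A3) and Proposition~\ref{prop:big},
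\[
(\ov M+\ov J_1+\ov J_2)^{n+1}\ll\delta^{-\beta}\ll M_\delta^n .
\]
The same bound then holds for all mixed products of these three nef bundles. For small rational $t>0$, apply (A2) to $\ov M+t\ov J_2$ and $t\ov J_1$, and use $\ov M^{n+1}\ge(n+1)M_\delta^n$. We get
\[
\widehat{\vol}\bigl(\ov M-t\,\ov\cO(f)\bigr)\ge(n+1)M_\delta^n\bigl(1-tI_\delta-O(t^2)\bigr),
\]
where the implied constant does not depend on $\delta$. By (A3), on a dense open subset of $U$ we have
\[
h_{\ov M_\delta}(u)-t\,h_{\ov\cO(f)}(u)\ge-tI_\delta-O(t^2).
\]
Hence $\limsup_\nu\mathbf E f(\sigma u)\le I_\delta+O(\delta/t+t)$. Letting $\delta$ and then $t$ tend to $0$ proves \eqref{eq:equi}.

\smallskip
\emph{Step 3: many tuples are close to the diagonal.} Let $\cV\subset\cY$ be a dense affine open subset on which $\mu$ takes values in $B$, $\cY\to B$ is smooth, and $\pi$ has constant rank $d'$ on the fibres. Put $y_i=\sigma(\tau_{x_0}x_i)$. With probability tending to $1$, the point $\tau_{x_0}x_1$ lies in $\cV$, and its height is bounded. So there is a compact set $\cK\subset\cV(\CC)$ which contains $y_1$ with probability at least $3/4$ for large $\nu$.

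Let $\eta>0$ be small and rational. From now on, implied constants do not depend on $\eta$. Since $\|\lambda(\tau_{x_0}x_1)\|\to0$, for large $\nu$ the point $y_1$ lies with probability at least $1/2$ in
\[
\cK_\eta=\{y\in\cK:|\lambda_j(y)|\le\eta\text{ for all }j\}.
\]
Locally on $\cV(\CC)$, we can take as relative holomorphic coordinates $d'$ functions coming from $\cA$ and $d-d'$ of the coordinates $u_j$. Replacing each of these $\mathrm{Re}\,u_j$ by $\lambda_j$ still gives a system of real coordinates. Hence each fibre of $\cK_\eta\to B(\CC)$ is a union of $O(\eta^{-(d+d')})$ sets of diameter at most $\eta$, for a fixed Riemannian metric.

Given $\sigma$ and $x_0$, the points $y_1,\dots,y_m$ are independent, identically distributed, and lie in one fibre. By H\"older's inequality, they all fall in the same one of these sets with probability $\gg\eta^{(m-1)(d+d')}$. When this happens, $\sigma u=(\tau_{y_1}y_i)_{i\geq2}$ is at distance $O(\eta)$ from the point $(e,\dots,e)$ above $\mu(y_1)$. This point lies in a fixed compact subset of $U(\CC)$. Let $f_\eta$ be a smooth function with values in $[0,1]$, equal to $1$ at all the points $\sigma u$ so obtained and supported at distance $O(\eta)$ from that compact set. Then
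\begin{equation}\label{eq:lower}
\limsup_\nu\mathbf E\,f_\eta(\sigma u)\gg\eta^{(m-1)(d+d')} .
\end{equation}

\smallskip
\emph{Step 4: the diagonal has little mass.} For $\delta\le\eta$ we have $c_1(\ov M_\delta)\le c_1(\ov M_\eta)+\delta^{-1}c_1(\ov E)$. Since $M_\delta^n\gg\delta^{-\beta}$, the right-hand side of \eqref{eq:equi} for $f=f_\eta$ is
\begin{equation}\label{eq:mass}
\ll\int f_\eta\,c_1(\ov E)^\beta\wedge c_1(\ov M_\eta)^{n-\beta}.
\end{equation}
Cover the above compact set by finitely many charts $(b,\zeta)$ of $U$, in which $b$ is a coordinate on $B$ and the section $(e,\dots,e)$ is $\zeta=0$. On the region $\|\zeta\|\ll\eta$, the form $c_1(\ov E)$ has a potential of size $O(\eta^2)$. Indeed, a Betti form has as potential a multiple of ${}^t(\mathrm{Im}\,z)(\mathrm{Im}\,\Omega)^{-1}(\mathrm{Im}\,z)$. On the same region the $\lambda_{ij}$ are $O(\eta)$, and $c_1(\ov N)$ has a bounded potential. So $c_1(\ov M_\eta)$ has a potential of size $O(\eta)$.

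After the substitution $\zeta\mapsto\eta\zeta$ the region becomes independent of $\eta$. The Chern--Levine--Nirenberg inequality \cite[Ch.~III, \S3]{Dem} now bounds \eqref{eq:mass} by $O(\eta^{2\beta}\eta^{n-\beta})$. With \eqref{eq:equi} and \eqref{eq:lower} this gives
\[
\eta^{(m-1)(d+d')}\ll\eta^{n+\beta},
\]
which contradicts \eqref{eq:exponent} as $\eta\to0$.
\end{proof}

\section{The uniform Mordell--Lang theorem}\label{sec:proof}

\begin{theorem}\label{thm:family}
Let $\cP$ be a $\Gm^r$-torsor over a projective abelian scheme over a variety $B$, and let $\cY\subset\cP$ be closed. There is a constant $c$ such that, for every $b\in B(\Qb)$, every $\Sigma\subset Y_b(\Qb)$ of finite rank $\rho$ is covered by at most $c^{1+\rho}$ sub-torsors contained in $Y_b$.
\end{theorem}

\begin{proof}
We use induction on the maximal dimension $d$ of the fibres, and then on $\dim B$. If $d=0$, the fibres are finite of bounded cardinality. Let $d\ge1$.

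\medskip
\noindent\textbf{(I) Reduction to a centred family.}
We may shrink $B$, pass to a finite cover, and treat the components of $\cY$ separately. So we may assume that $B$ is irreducible, that the fibres are irreducible of dimension $d$, and that $\cY$ has a section, which we take as base point. Restricting $\cP$ to the abelian subscheme generated by $\pi(\cY)$, we may assume that the fibres are generating.

Suppose that the geometric generic fibre is not rigid, and spread out the identity component $G$ of its stabilizer. Let $C$ be the image of $G$ in $A$. Then $P/G$ is a torsor under the torus $T/(G\cap T)$ over $A/C$, and $Y$ is the preimage of $Y/G$, which has smaller dimension. The line bundles defining $P/G$ pull back to combinations of the $L_j$. So the image of $\Sigma$ has rank at most $\rho$. Preimages of sub-torsors are sub-torsors, and we conclude by induction.

We may therefore assume that the fibres are rigid. After a further cover and shrinking, the family is pulled back from $\fB$, with integral fibres $\ov Y_b$. Let $B'$ be a smooth affine dense open subset of the closure of $\mu(\cY)$, contained in $\mu(\cY)$. The universal family over $B'$ is centred. For any dense open $B''\subset B'$ and general $b\in B$, some $\tau_x$ identifies $Y_b\subset P_b$ with a fibre over $B''$. The maps $\tau_x$ preserve ranks and sub-torsors. So it suffices to prove the statement over \emph{some} dense open subset of the base of a centred family.

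\medskip
\noindent\textbf{(II) Counting in a centred family.}
Let $c_0\ge1$ be a constant valid in Lemma~\ref{lem:mumford} and in Propositions~\ref{prop:vojta} and~\ref{prop:gap}. Shrink $B^0$ so that $\cZ$ contains no fibre over it. Let $b\in B^0(\Qb)$ and let $\Sigma\subset Y_b(\Qb)$ have rank $\rho$. The points $x\in Y_b$ with $\mu(x)\notin B^0$ form a proper closed subset, since $\mu(e)=b$. The induction hypothesis applies to the family of these subsets, so we discard these points from $\Sigma$.

Choose $x_0\in\Sigma$ such that $h(\mu(x_0))$ is at most twice the infimum of $h\circ\mu$ on $\Sigma$. Applying $\tau_{x_0}$, we may assume that $e\in\Sigma$ and that $h(b)\le2h(\mu(x))$ for all $x\in\Sigma$. Then Lemma~\ref{lem:mumford} gives
\begin{equation}\label{eq:w}
w(x):=\max(h(b),|x|)\le3c_0\,h(\mu(x))\qquad(x\in\Sigma).
\end{equation}
The vectors $\pi(x)$ and $\lambda(x)$ lie in two normed spaces of dimension at most $\rho$, with norms $\hh^{1/2}$ and $\|\cdot\|$. Recall that a ball of radius $1$ in such a space is covered by $(1+2/t)^\rho$ balls of radius $t$.

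Call \emph{window} a set $\{x\in\Sigma:R\le w(x)\le2c_0R\}$. A window splits into at most $c_1^\rho$ parts, in each of which $|x:y|\le R/(3c_0^2)$. Let $x$ belong to one of these parts. By \eqref{eq:w}, $\tau_x$ maps this part into
\[
\{y\in Y_{\mu(x)}:|y|\le h(\mu(x))/c_0\}.
\]
By Proposition~\ref{prop:gap}, this set lies in a hypersurface section of degree at most $c_0$. These sections form finitely many families with fibres of dimension less than $d$. By induction, each window is covered by $c_2^{1+\rho}$ sub-torsors contained in $Y_b$.

The points of $\Sigma\cap\cZ$ are covered by induction, and the points with $|x|\le c_0h(b)$ lie in one window. Split the remaining points into at most $c_3^\rho$ classes, according to the position of $(\pi(x)/\sqrt{|x|},\lambda(x)/|x|)$, so that any two points of one class satisfy the last inequality of Proposition~\ref{prop:vojta}. In a given class let $R_1$ be the infimum of $|x|$. Choose $y_1$ with $|y_1|\le2R_1$, remove the window with $R=R_1$, and repeat. The chosen points satisfy $|y_{i+1}|\ge c_0|y_i|$. By Proposition~\ref{prop:vojta}, the process stops after at most $m-1$ steps. So we have used at most $1+(m-1)c_3^\rho$ windows, and the theorem follows.
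\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The pairs $(A,\Theta)$ with $\Theta^g\le\Delta$ occur in finitely many families. Since $\Theta\pm L_j$ are ample, the intersection numbers $L_j^k\Theta^{g-k}$ are bounded. So the $L_j$ also occur in finitely many families \cite[Exp.~XIII]{SGA6}, and so do the closed subsets of $\ov P$ of bounded degree. Apply Theorem~\ref{thm:family}.
\end{proof}

\section{Integral points}\label{sec:integral}

\begin{lemma}\label{lem:integral}
Let $\cP$ be a $\Gm^r$-torsor over a connected model $\cA$ of $A$, and let $v\notin S$. Then each $\lambda_{j,v}$ is constant on $\cP(\cO_v)$.
\end{lemma}

\begin{proof}
Let $\cL$ be the $j$-th line bundle on $\cA_{\cO_v}$. Let $f$ be the logarithm of the ratio between the canonical norm and the model norm of $\cL$. It is a bounded function on the compact group $\cA(\cO_v)$, and we have to show that it is constant.

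The scheme $\cA_{\cO_v}^3$ is regular, and its special fibre is an irreducible principal divisor. So the cube isomorphism of the generic fibre, normalized at the origin, extends to $\cA_{\cO_v}^3$. It is therefore an isometry for both norms, and the third differences of $f$ vanish. For each $a$, the function $k\mapsto f(ka)$ is then a bounded polynomial, and so $f(a)=f(0)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:integral}]
By Lemma~\ref{lem:integral}, the set $\cP(\cO_S)$ has rank at most $\rk A(K)+r|S|$. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:siegel}]
Let $D$ be the generic fibre of $\mathcal D$. Take $\cP=\cO(\mathcal D)^\times$ and $\Theta=2D$, and let $Y$ be the image of $A\setminus D$ under the canonical section. Then $Y$ is closed in $P$, of degree $5^gD^g$, and $(\cA\setminus\mathcal D)(\cO_S)$ injects into $Y\cap\cP(\cO_S)$. A sub-torsor contained in $Y$ maps isomorphically onto a coset disjoint from $D$. As $D$ is ample, it is a point. Apply Corollary~\ref{cor:integral}.
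\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eds}]
The smooth locus $\cA$ of the Weierstrass model over $\cO_S$ is a connected model, and $Q\in\cA(\cO_S)$. Let $\cL$ be the line bundle of the zero section and let $s$ be its canonical section. Then $\epsilon_n=s(nQ)/W_n$ generates $(nQ)^*\cL$.

Suppose that $W_n=u_1+\dots+u_l$ with $u_j\in\cO_S^\times$ and with $l\le k$ minimal, so that no non-empty subsum vanishes. Then $x=(u_1\epsilon_n,\dots,u_l\epsilon_n)$ is an integral point of the torsor $(\cL^\times)^l$. It lies on the closed subset
\[
Y=\{x_1+\dots+x_l=s\},
\]
whose degree is bounded in terms of $l$. By Lemma~\ref{lem:integral}, the set of these points has rank at most $1+l|S|$.

Let $Z\subset Y$ be a sub-torsor through $x$, under a subgroup $T_1\subset\Gm^l$. Then $\sum t_ju_j=W_n$ for all $(t_j)\in T_1$. Since no subsum vanishes, the linear independence of characters shows that $T_1$ is trivial. So $Z$ maps isomorphically onto a coset. This coset is not the whole curve, because $\cL$ has degree $1$. Hence $Z=\{x\}$. Different values of $n$ give different points, and we conclude by Theorem~\ref{thm:main}.
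\end{proof}

\begin{remark}
Corollary~\ref{cor:siegel} used the fact that removing a divisor amounts to enlarging the torsor. This works in general. If $f$ is a section of $\pi^*L$ on $P$, then its graph identifies $Y\setminus\{f=0\}$ with a closed subset of $P\times_AL^\times$. By the d\'evissage of \cite[Proposition 1.2]{BB}, every line bundle on a semi-abelian variety over $\Qb$ is of the form $\pi^*L$. So Theorem~\ref{thm:main} also applies to the complements of divisors studied in \cite{V2}.
\end{remark}

\begin{remark}
The proof gives no explicit value for $c$. It is confined to $\Qb$, since our notion of rank uses heights. Corollary~\ref{cor:siegel} counts points of connected models, so it does not settle Lang's conjecture on integral points of quasi-minimal Weierstrass equations, where points with singular reduction are allowed.
\end{remark}

\end{document}
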